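\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\newcommand{\jmp}[1]{[\![#1]\!]}
\newcommand{\pd}{\partial}
\newcommand{\wtd}[1]{\widetilde{#1}}
\newcommand{\Bc}{\mathbf{c}}\newcommand{\Be}{\mathbf{e}}
\newcommand{\Bf}{\mathbf{f}}\newcommand{\Bg}{\mathbf{g}}
\newcommand{\Bn}{\mathbf{n}}\newcommand{\Bu}{\mathbf{u}}
\newcommand{\Bv}{\mathbf{v}}\newcommand{\Bw}{\mathbf{w}}
\newcommand{\BA}{\mathbf{A}}\newcommand{\BC}{\mathbf{C}}
\newcommand{\BD}{\mathbf{D}}\newcommand{\BF}{\mathbf{F}}
\newcommand{\BG}{\mathbf{G}}\newcommand{\BI}{\mathbf{I}}
\newcommand{\BR}{\mathbf{R}}\newcommand{\BT}{\mathbf{T}}
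\newcommand{\BU}{\mathbf{U}}\newcommand{\BZ}{\mathbf{Z}}
\newcommand{\CE}{\mathcal{E}}\newcommand{\CK}{\mathcal{K}}
\newcommand{\CR}{\mathcal{R}}\newcommand{\CS}{\mathcal{S}}
\newcommand{\CV}{\mathcal{V}}\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\SST}{\mathsf{T}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Instability of two-layer shear flows]
{Instability of two-layer shear flows with a viscosity jump for the two-phase Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the plane Couette flow of two immiscible fluids with different viscosities is nonlinearly unstable at all large Reynolds numbers. The densities, the depths, the horizontal period, the surface tension, and gravity are arbitrary, and the largest growth rate is of the order of the shear rate. For equal densities and zero surface tension, the flow is nonlinearly unstable at every positive Reynolds number. Both results extend to Couette-Poiseuille flows. They contrast with Romanov's stability theorem for one fluid, and they confirm a prediction made by Hooper and Boyd (1983) from asymptotic and numerical calculations. We locate zeros of a boundary symbol by Rouch\'e's theorem, as Saito (2021) did for fluids at rest, and we construct a growing solution of the nonlinear problem as a convergent exponential series.
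\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let two immiscible, viscous, incompressible fluids fill the channel $\Omega=\BT\times(-b_-,b_+)$, where $\BT=\BR/(2\pi/k_1)\BZ$ and $k_1,b_\pm>0$. At time $t$ they occupy
\begin{equation*}
\Omega_\pm(t)=\{(x_1,x_2)\in\Omega : \pm(x_2-H(x_1,t))>0\},
\end{equation*}
and they meet along $\Gamma(t)=\{x_2=H(x_1,t)\}$. Their densities $\rho_\pm$ and viscosities $\mu_\pm$ are positive constants, and $\nu_\pm=\mu_\pm/\rho_\pm$. We write $\rho,\mu,\nu$ for the corresponding piecewise constant functions, and $\jmp{f}$ for the upper value of $f$ on the interface minus the lower value. For $\tau>0$ and $\beta\in\BR$, set
\begin{equation*}
V_\pm(y)=\frac{\tau}{\mu_\pm}(y+\beta y^2).
\end{equation*}
We study the system
\begin{equation}\label{eq:NS}
\left\{\begin{aligned}
\pd_tH&=\BU\cdot\Bn && \text{on $\Gamma(t)$,}\\
\rho(\pd_t\BU+\BU\cdot\nabla\BU)-\Dv(\mu\BD(\BU)-P\BI)&=-2\beta\tau\Be_1 && \text{in $\Omega_\pm(t)$,}\\
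\dv\BU&=0 && \text{in $\Omega_\pm(t)$,}\\
-\jmp{(\mu\BD(\BU)-P\BI)\Bn}&=(\sigma\CK(H)+\jmp{\rho}\gamma_aH)\Bn && \text{on $\Gamma(t)$,}\\
\jmp{\BU}&=0 && \text{on $\Gamma(t)$,}\\
\BU&=V_\pm(\pm b_\pm)\Be_1 && \text{on $x_2=\pm b_\pm$.}
\end{aligned}\right.
\end{equation}
Here $\BU=(U_1,U_2)^\SST$ is the velocity and $P$ is the pressure without its hydrostatic part and its mean gradient. Moreover
\begin{equation*}
\BD(\BU)=\nabla\BU+(\nabla\BU)^\SST,\quad \Bn=(-\pd_1H,1)^\SST,\quad
\CK(H)=\pd_1\Big(\frac{\pd_1H}{\sqrt{1+(\pd_1H)^2}}\Big).
\end{equation*}
The constants $\sigma\geq0$ and $\gamma_a\geq 0$ are the surface tension coefficient and the acceleration of gravity.

System \eqref{eq:NS} has the steady solution
\begin{equation}\label{eq:base}
H=0,\quad \BU=V_\pm(x_2)\Be_1,\quad P=0.
\end{equation}
The number $\tau$ is the shear stress on the interface, and the Reynolds number is proportional to it. Up to a Galilean transformation and a reflection, \eqref{eq:base} is the general Couette-Poiseuille flow with nonzero interfacial stress. We always assume that neither wall moves with the speed of the interface, that is,
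\begin{equation}\label{ass:wall}
1+\beta b_+\neq0,\quad 1-\beta b_-\neq 0.
\end{equation}
This holds for Couette flow, where $\beta=0$, and for Poiseuille flow, where the two wall velocities coincide.

For a single fluid, Romanov \cite{Rom73} proved that plane Couette flow is stable at every Reynolds number; see \cite{CLWZ20} for a quantitative nonlinear result. Yih \cite{Yih67} discovered by a long-wave expansion that a viscosity jump can destroy this stability, depending on the ratios of the depths and of the material constants. Hooper and Boyd \cite{HB83} studied two unbounded layers. They concluded from asymptotic and numerical calculations that the flow is always unstable when there is no surface tension. The leading term of their short-wave growth rate is positive exactly when $\jmp{\mu}\jmp{\mu\nu}>0$, so it does not decide the question for all pairs of fluids. Further expansions and computations can be found in \cite{Ren85,HB87,YH88,CH00} and in the book \cite{JR93}.

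On the rigorous side, Renardy and Joseph \cite{RJ86} proved a Hopf bifurcation theorem for two-layer flows under hypotheses on the critical eigenvalues. Krstic \cite{Kr26} recently studied the suppression of Yih's instability by wall actuation. Nonlinear Rayleigh-Taylor instability of two viscous fluids at rest was proved in \cite{PS10,WT12}. To our knowledge, the following question has remained open, even for the linearized equations: does every viscosity jump make the two-layer Couette flow unstable at large Reynolds numbers? We answer it affirmatively for the nonlinear system \eqref{eq:NS}.

Let $\dot I=(-b_-,0)\cup(0,b_+)$, and let $V=V_\pm$ for $\pm y>0$. Linearizing \eqref{eq:NS} at \eqref{eq:base} and inserting the factor $e^{ikx_1+\lambda t}$ leads to the resolvent problem
\begin{equation}\label{eq:res}
\left\{\begin{aligned}
\rho(\lambda+ikV)\Bu+\rho V'u_2\Be_1-\mu\Delta_k\Bu+\nabla_k\Fp=\Bf,\quad \nabla_k\cdot\Bu&=0 \quad\text{in $\dot I$,}\\
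-\jmp{(\mu\BD_k(\Bu)-\Fp\BI)\Be_2}+S_kh\Be_2&=\Bg,\\
\lambda h-u_2(0)=0,\quad \jmp{\Bu}+\jmp{V'}h\Be_1=0,\quad \Bu(\pm b_\pm)&=0.
\end{aligned}\right.
\end{equation}
Here $S_k=\sigma k^2-\jmp{\rho}\gamma_a$, and $\nabla_k,\Delta_k,\BD_k$ are obtained by replacing $(\pd_1,\pd_2)$ with $(ik,\pd_y)$.

Our method comes from Saito \cite{Sai21}, who treated two unbounded layers at rest. Starting from the solution formulas of Shibata and Shimizu \cite{SS11}, he reduced the problem to a scalar boundary symbol. He then located its low frequency zeros by Rouch\'e's theorem and an explicit comparison function. Their real parts are negative and are produced by the viscous layers along the interface. We follow the same plan in the presence of shear, where these layers are described by Airy functions. At high frequency we justify the expansion of \cite{HB83}. At low frequency we obtain a comparison function which has a zero in the sector $|\arg\xi|<\pi/3$ whenever $\jmp{\mu}\jmp{\nu}<0$. The two regimes together cover all pairs of fluids with $\mu_+\neq\mu_-$.

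The remaining sections are arranged as follows. Section 2 fixes the notation and states the results. Section 3 derives the boundary symbol, and Section 4 locates its zeros. Section 5 estimates the growth rates of the linearized problem. Section 6 proves the nonlinear instability. The facts needed about Airy functions are collected in the appendix.

\section{Notation and main results}

\subsection{Notation}
The norm and the inner product of $L_2(\dot I)$ are denoted by $\|\cdot\|$ and $(\cdot,\cdot)$. Derivatives on $\dot I$ are taken in each interval separately, and $H^r$ is the $L_2$-Sobolev space. For an integer $r\geq0$ and $\kappa\geq1$, set
\begin{equation*}
|u|_{r,\kappa}=\sum_{j=0}^r\kappa^{r-j}\|\pd_y^ju\|.
\end{equation*}
We shall use the elementary inequalities
\begin{equation}\label{eq:sob}
\|u\|_{L_\infty(\dot I)}\leq C\kappa^{1/2-r}|u|_{r,\kappa}\quad(r\geq1),\qquad
\|u'\|\leq C(\kappa\|u\|+\kappa^{-1}\|u''\|).
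\end{equation}
The letters $c$ and $C$ stand for positive constants. They may depend on $\rho_\pm$, $\mu_\pm$, $b_\pm$, $k_1$, $\beta$, $\sigma$, $\gamma_a$, and they depend on $\tau$ only where this is stated.

We call $\lambda\in\BC$ an \emph{eigenvalue with wave number} $k\in k_1\BZ\setminus\{0\}$ if \eqref{eq:res} with $\Bf=0$ and $\Bg=0$ has a solution with $(\Bu,h)\neq0$. The largest growth rate is
\begin{equation*}
\Lambda(\tau)=\sup\{\Re\lambda : \text{$\lambda$ is an eigenvalue}\}.
\end{equation*}
Proposition \ref{prp:upper} shows that $\Lambda(\tau)<\infty$. Finally, we set
\begin{equation}\label{dfn:c}
c_1=\frac{(\mu_++\mu_-)^2}{\mu_+\mu_-},\qquad
c_*=\frac{1}{2c_1}\jmp{\mu^{-1}}\jmp{(\mu\nu)^{-1}}.
\end{equation}
Thus $c_*>0$ if and only if $\jmp{\mu}\jmp{\mu\nu}>0$.

\subsection{Main results}
We begin with the passage from eigenvalues to solutions of \eqref{eq:NS}. It holds with and without surface tension.

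\begin{thm}\label{thm:nonlinear}
Suppose $\Lambda(\tau)>0$, and let $r\geq4$ be an integer. Then there exist $\gamma\in(\Lambda(\tau)/2,\Lambda(\tau)]$ and a classical solution $(H,\BU,P)$ of \eqref{eq:NS} on $-\infty<t\leq0$ such that
\begin{align*}
\|H(t)\|_{H^r(\BT)}+\sum_\pm\|\BU(t)-V_\pm(x_2)\Be_1\|_{H^r(\Omega_\pm(t))}&\leq Ce^{\gamma t},\\
\|U_2(t)\|_{L_2(\Omega)}&\geq ce^{\gamma t}
\end{align*}
for all $t\leq0$. The constants $c$ and $C$ may depend on $\tau$ and $r$.
\end{thm}

Let $0<\delta<1$ and shift this solution in time by $T_\delta=\gamma^{-1}\log(1/\delta)$. Its initial distance from \eqref{eq:base} in $H^r$ is then at most $C\delta$, while $\|U_2(T_\delta)\|_{L_2(\Omega)}\geq c$. When the conclusion of Theorem \ref{thm:nonlinear} holds, we say that \eqref{eq:base} is \emph{nonlinearly unstable}.

The next theorem concerns large Reynolds numbers.

\begin{thm}\label{thm:large}
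Suppose $\mu_+\neq\mu_-$. Then there are positive constants $\tau_0$, $c$, $C$ such that
\begin{equation*}
c\tau\leq\Lambda(\tau)\leq C\tau\quad\text{for all $\tau\geq\tau_0$.}
\end{equation*}
\end{thm}

In the following theorem the Reynolds number is arbitrary.

\begin{thm}\label{thm:all}
Suppose $c_*>0$ and $\jmp{\rho}\gamma_a=0$, and let $\tau>0$.
\begin{enumerate}[$(1)$]
\item If $\sigma=0$, then for every large $k\in k_1\BZ$ there is an eigenvalue $\lambda_k$ with wave number $k$, and
$\lambda_k=c_*\tau^2k^{-2}(1+O(k^{-1}))$ as $k\to\infty$.
\item There is $\sigma_0=\sigma_0(\tau)>0$ such that $\Lambda(\tau)>0$ for $0\leq\sigma\leq\sigma_0$.
\end{enumerate}
\end{thm}

If $\rho_+=\rho_-$ and $\mu_+\neq\mu_-$, then $c_*>0$. Hence the three theorems give our main result.

\begin{thm}\label{thm:main}
Suppose $\mu_+\neq\mu_-$.
\begin{enumerate}[$(1)$]
\item For arbitrary $\rho_\pm$, $b_\pm$, $k_1$, $\sigma$, $\gamma_a$, the flow \eqref{eq:base} is nonlinearly unstable for all sufficiently large $\tau$, with a growth rate $\gamma$ comparable to $\tau$.
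\item If $\rho_+=\rho_-$, then for every $\tau>0$ the flow \eqref{eq:base} is nonlinearly unstable when $\sigma=0$ and when $\sigma$ is sufficiently small.
\end{enumerate}
\end{thm}

\begin{rmk}
\begin{enumerate}[$(1)$]
\item Let $\beta=\sigma=0$ and $\rho_+=\rho_-$. If $\mu_+=\mu_-$, then no eigenvalue has positive real part, by \cite{Rom73}. So in this case $\Lambda(\tau)>0$ if and only if $\mu_+\neq\mu_-$, for each $\tau>0$.
\item Theorem $\ref{thm:large}$ cannot hold for all $\tau$ in general; see Proposition $\ref{prp:upper}$ $(2)$. We do not determine the critical value of $\tau$.
\item Our solutions also solve the three-dimensional problem, so Theorem $\ref{thm:main}$ holds in periodic three-dimensional channels as well.
\end{enumerate}
\end{rmk}

\section{Representation formulas for solutions}

Throughout this section $k>0$, $\Bf=0$, and $\Bg=0$.

\subsection{Reduction to scalar equations}
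Write $\Bu=(\psi',-ik\psi)^\SST$ and $\omega=\psi''-k^2\psi$, and eliminate $\Fp$ by means of the first component of the momentum equation. Then \eqref{eq:res} is equivalent to
\begin{gather*}
(\lambda+ikV)\omega-ikV''\psi=\nu(\omega''-k^2\omega)\ \text{ in $\dot I$},\qquad \psi(\pm b_\pm)=\psi'(\pm b_\pm)=0,\\
\lambda h=-ik\psi(0),\quad \jmp{\psi}=0,\quad \jmp{\psi'}+\jmp{V'}h=0,\quad \jmp{\mu(\omega+2k^2\psi)}=0,\\
\jmp{\rho(\lambda\psi'-ikV'\psi)-\mu\omega'+2k^2\mu\psi'}=ikS_kh.
\end{gather*}
We rescale by
\begin{equation}\label{eq:scale}
\zeta=\frac{\lambda}{k^2},\quad s=\frac{\tau}{k^2},\quad S=\frac{S_k}{k^3},\quad \wtd h=kh,\quad d_\pm=kb_\pm,
\end{equation}
and we define for $0<Y<d_\pm$
\begin{gather*}
\varphi_\pm(Y)=\psi(\pm Y/k),\qquad \omega_\pm=\varphi_\pm''-\varphi_\pm,\\
\alpha_\pm=\pm s/\mu_\pm,\qquad W_\pm(Y)=\alpha_\pm Y(1\pm\beta Y/k).
\end{gather*}
The equations in the two layers become
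\begin{equation}\label{eq:layer}
-\omega_\pm''+\Big(1+\frac{\zeta+iW_\pm}{\nu_\pm}\Big)\omega_\pm=\frac{iW_\pm''}{\nu_\pm}\varphi_\pm,\qquad
\varphi_\pm(d_\pm)=\varphi_\pm'(d_\pm)=0.
\end{equation}
Let $\theta$ denote the common value of the rescaled tangential stresses. The interface conditions read
\begin{gather}
\varphi_\pm(0)=i\zeta\wtd h,\qquad \omega_\pm(0)=\theta/\mu_\pm-2i\zeta\wtd h,\label{eq:int1}\\
\left\{\begin{aligned}
\sum_\pm\varphi_\pm'(0)&=-s\jmp{\mu^{-1}}\wtd h,\\
\sum_\pm\big\{(\rho_\pm\zeta+2\mu_\pm)\varphi_\pm'(0)-i\rho_\pm\alpha_\pm\varphi_\pm(0)-\mu_\pm\omega_\pm'(0)\big\}&=iS\wtd h.
\end{aligned}\right.\label{eq:int2}
\end{gather}

\subsection{Solution formulas for unbounded layers}
We first take $d_\pm=\infty$ and $W_\pm=\alpha_\pm Y$, which is the setting of \cite{HB83}. Let $\Re\zeta\geq0$ and $s>0$, and set $q_\pm=1+(\zeta+i\alpha_\pm Y)/\nu_\pm$. The decaying solution of $w_\pm''=q_\pm w_\pm$ with $w_\pm(0)=1$ is
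\begin{equation}\label{eq:airy}
w_\pm(Y)=\frac{\Ai(z_\pm+e^{\pm i\pi/6}Y/\delta_\pm)}{\Ai(z_\pm)},
\end{equation}
where
\begin{equation*}
\delta_\pm=\Big(\frac{\mu_\pm\nu_\pm}{s}\Big)^{1/3},\qquad
z_\pm=e^{\mp i\pi/3}\delta_\pm^2\Big(1+\frac{\zeta}{\nu_\pm}\Big).
\end{equation*}
The denominator does not vanish, because the zeros of $\Ai$ are negative real numbers.

Two simple facts about a potential $q$ with $\Re q\geq1$ will be used several times. First, if $-u''+qu=f$ and $u$ vanishes at both ends of an interval (or decays exponentially, together with $u'$, at an infinite end), then multiplication by $\bar u$ gives
\begin{equation}\label{eq:energy1d}
\|u\|_{H^1}\leq\|f\|_{L_2}.
\end{equation}
Secondly, if $u''=qu$, then $|u|''\geq|u|$ wherever $u\neq0$. By the maximum principle, $|u|$ is bounded by the solution of $v''=v$ with the same boundary values as $|u|$. In particular $|w_\pm(Y)|\leq e^{-Y}$.

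Given $\varphi_0,\omega_0\in\BC$, the function
\begin{equation}\label{eq:phiinf}
\varphi_\pm^\infty(Y)=\varphi_0e^{-Y}-\frac{\omega_0}{2}\int_0^\infty\big(e^{-|Y-Y'|}-e^{-Y-Y'}\big)w_\pm(Y')\,dY'
\end{equation}
satisfies $\varphi_\pm^\infty(0)=\varphi_0$ and $\omega_\pm^\infty:=(\varphi_\pm^\infty)''-\varphi_\pm^\infty=\omega_0w_\pm$. Moreover
\begin{equation}\label{eq:traces}
(\varphi_\pm^\infty)'(0)=-\varphi_0-J_\pm\omega_0,\qquad (\omega_\pm^\infty)'(0)=-Q_\pm\omega_0,
\end{equation}
where
\begin{equation*}
J_\pm=\int_0^\infty e^{-Y}w_\pm\,dY,\qquad
Q_\pm=-w_\pm'(0)=1+\int_0^\infty e^{-Y}(q_\pm-1)w_\pm\,dY.
\end{equation*}
The last identity follows by integrating $e^{-Y}(w_\pm''-w_\pm)$. We insert \eqref{eq:int1} and \eqref{eq:traces} into \eqref{eq:int2} and obtain
\begin{equation}\label{eq:matrix}
\begin{pmatrix}L_{11}& i\zeta L_{12}-s\jmp{\mu^{-1}}\\ L_{21}&-i(\zeta L_{22}+S)\end{pmatrix}
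\begin{pmatrix}\theta\\ \wtd h\end{pmatrix}=0,
\end{equation}
with
\begin{gather*}
L_{11}=\sum_\pm\frac{J_\pm}{\mu_\pm},\qquad L_{12}=\sum_\pm(1-2J_\pm),\qquad
L_{21}=\sum_\pm\Big\{Q_\pm-\Big(\frac{\zeta}{\nu_\pm}+2\Big)J_\pm\Big\},\\
L_{22}=\sum_\pm\big\{(\rho_\pm\zeta+2\mu_\pm)(1-2J_\pm)+i\rho_\pm\alpha_\pm+2\mu_\pm Q_\pm\big\}.
\end{gather*}
The determinant of \eqref{eq:matrix} equals $-iL$, where $L$ is the \emph{boundary symbol}
\begin{equation}\label{dfn:L}
L(\zeta,s,S)=L_{11}(\zeta L_{22}+S)+L_{21}(\zeta L_{12}+is\jmp{\mu^{-1}}).
\end{equation}
It is holomorphic in $\zeta$ and jointly continuous for $\Re\zeta\geq0$, $s>0$.

\begin{rmk}
For $s=0$ one has $w_\pm=e^{-B_\pm Y}$ with $B_\pm=(1+\zeta/\nu_\pm)^{1/2}$. With $D_\pm=\mu_\pm B_\pm+\mu_\mp$, the product $\mu_+\mu_-(B_++1)(B_-+1)L$ then equals
\begin{equation*}
(D_++D_-)\{(\rho_++\rho_-)\zeta^2+S\}+4D_+D_-\zeta,
\end{equation*}
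which is the boundary symbol of \cite{Sai21} at unit frequency.
\end{rmk}

\subsection{Solution formulas for the channel}
Fix $M\geq1$. In this subsection $\Re\zeta\geq0$, $|\zeta|\leq M$, and $0<s\leq M$. The constants may depend on $M$, and we put $\varepsilon_k=s/k+e^{-ck}$ with a small $c>0$.

\begin{lem}\label{lem:wall}
For all large $k$ and all $\varphi_0,\omega_0\in\BC$, problem \eqref{eq:layer} has a solution with $\varphi_\pm(0)=\varphi_0$, $\omega_\pm(0)=\omega_0$, and
\begin{equation*}
|\varphi_\pm'(0)+\varphi_0+J_\pm\omega_0|+|\omega_\pm'(0)+Q_\pm\omega_0|\leq C\varepsilon_k(|\varphi_0|+|\omega_0|).
\end{equation*}
The solution is linear in $(\varphi_0,\omega_0)$ and holomorphic in $\zeta$.
\end{lem}

\begin{proof}
We drop the signs $\pm$ and set $\wtd q=1+(\zeta+iW)/\nu$. Norms are taken over $(0,d)$ unless another interval is shown.

{\bf Step 1.} Let $\wtd w''=\wtd q\wtd w$ with $\wtd w(0)=0$ and $\wtd w(d)=1$. By the maximum principle, $|\wtd w|\leq G:=\sinh Y/\sinh d$. We compare $\wtd w$ with
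\begin{equation*}
E=\frac{\sinh(BY)}{\sinh(Bd)},\qquad B=\wtd q(d)^{1/2}.
\end{equation*}
Note that $\Re B\geq\max\{1,|B|/\sqrt2\}$, $|B|\leq Cd^{1/2}$, and $|E|\leq Ce^{-(\Re B)(d-Y)}$. The difference $\wtd w-E$ vanishes at both ends and satisfies
\begin{equation*}
-(\wtd w-E)''+\wtd q(\wtd w-E)=(\wtd q(d)-\wtd q)E.
\end{equation*}
Since $|W'|\leq Cs$, inequality \eqref{eq:energy1d} gives $\|\wtd w-E\|_{L_2}\leq Cs|B|^{-3/2}$.

We claim that $s|B|^{-1/2}\to0$ uniformly as $k\to\infty$. This is clear if $s\leq d^{-1/2}$. If $s>d^{-1/2}$, then \eqref{ass:wall} yields $|B|^2\geq(|W(d)|-M)/\nu\geq cd^{1/2}$, and the claim follows again. Furthermore $E=e^{-B(d-Y)}+O(e^{-d})$ and $G=e^{Y-d}+O(e^{-d})$. Therefore
\begin{equation}\label{eq:wallint}
\int_0^d\wtd wG\,dY=\frac{1}{B+1}+o(|B|^{-1}),\qquad
\|\wtd w-E\|_{L_2}+\|E\|_{L_1}\leq\frac{C}{|B|}.
\end{equation}

{\bf Step 2.} For $f\in L_2(0,d)$ we solve
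\begin{equation}\label{eq:aux}
-\omega''+\wtd q\omega=f,\quad \varphi''-\varphi=\omega,\quad \varphi(0)=\omega(0)=\varphi(d)=\varphi'(d)=0.
\end{equation}
Let $\omega_1$ solve the first equation with zero values at both ends, so that $\|\omega_1\|_{L_2}\leq\|f\|_{L_2}$. Put $\omega=\omega_1+m\wtd w$, where $m$ is chosen so that $\int_0^d\omega G\,dY=0$. By \eqref{eq:wallint}, this is possible and $|m|\leq C|B|\|f\|_{L_2}$. Then
\begin{equation*}
\varphi(Y)=\int_Y^d\sinh(Y'-Y)\,\omega(Y')\,dY'
\end{equation*}
solves \eqref{eq:aux}.

By \eqref{eq:wallint}, the norm of $\omega$ in $L_1+L_2$ is at most $C\|f\|_{L_2}$. Since $\varphi$ vanishes at both ends, multiplication of $\varphi''-\varphi=\omega$ by $\bar\varphi$ gives $\|\varphi\|_{H^1}\leq C\|f\|_{L_2}$. On $(0,1)$ the potential $\wtd q$ is bounded and $|m\wtd w|\leq C|B|e^{-d}\|f\|_{L_2}$. So the equations bound $\omega$ and $\varphi$ in $H^2(0,1)$, and we arrive at
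\begin{equation}\label{eq:auxest}
\|\varphi\|_{L_2}+|\varphi'(0)|+|\omega'(0)|\leq C\|f\|_{L_2}.
\end{equation}
As $|W''|\leq Cs/k$, a Neumann series gives the same conclusion when $f$ in \eqref{eq:aux} is replaced by $f+iW''\varphi/\nu$.

{\bf Step 3.} From $|w|\leq e^{-Y}$ and $w''=qw$ we see that the function \eqref{eq:phiinf} and its first four derivatives are bounded by $Ce^{-Y/2}(|\varphi_0|+|\omega_0|)$. Multiply it by $\chi_0(Y/d)$, where $\chi_0$ is smooth, equals $1$ on $[0,1/2]$, and vanishes near $1$. We have $|W-\alpha Y|\leq CsY^2/k$ and $|W''|\leq Cs/k$. Hence the product solves \eqref{eq:layer} up to an error whose $L_2$ norm is at most $C\varepsilon_k(|\varphi_0|+|\omega_0|)$. We remove this error by Step 2. The asserted estimate follows from \eqref{eq:traces} and \eqref{eq:auxest}. Every step of the construction is linear and holomorphic in $\zeta$.
\end{proof}

We now use these solutions in \eqref{eq:int1} and \eqref{eq:int2}. The result is a system of the form \eqref{eq:matrix} with slightly different coefficients, and so we have

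\begin{prp}\label{prp:channel}
For all large $k\in k_1\BZ$ there are functions $L_{ij}^k(\zeta,s)$, holomorphic in $\zeta$, such that
\begin{equation*}
|L_{ij}^k-L_{ij}|\leq C\varepsilon_k\quad(i,j=1,2)
\end{equation*}
and the following holds. Define $L^k$ by \eqref{dfn:L} with $L_{ij}^k$ in place of $L_{ij}$. If $L^k(\zeta,\tau/k^2,S_k/k^3)=0$, then $k^2\zeta$ is an eigenvalue with wave number $k$.
\end{prp}

\section{Analysis of boundary symbol}

By \eqref{eq:scale}, low frequency corresponds to $s\to\infty$ and high frequency to $s\to0$.

\subsection{Analysis of low frequency part}
In this subsection we assume $\jmp{\mu}\jmp{\nu}<0$. Put $m_1=\mu_+/\mu_-$ and $m_2=\rho_+/\rho_-$. The assumption means that $1<m_1<m_2$ or $m_2<m_1<1$, and hence
\begin{equation}\label{eq:ratio}
\frac{\jmp{\rho}}{\jmp{\mu}}\sqrt{\nu_+\nu_-}=\frac{m_2^{1/2}-m_2^{-1/2}}{m_1^{1/2}-m_1^{-1/2}}>1.
\end{equation}
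We introduce
\begin{equation}\label{dfn:MN}
M(z)=-\frac{\Ai'(z)}{\Ai(z)},\qquad N(z)=\frac{1}{\Ai(z)}\int_z^\infty\Ai(z')\,dz'.
\end{equation}
With $\ell_\pm=(\mu_\pm\nu_\pm)^{1/3}$ and $z_\pm^0=e^{\mp i\pi/3}\ell_\pm^2\xi/\nu_\pm$, define
\begin{equation*}
Q_\pm^0(\xi)=\ell_\pm^{-1}e^{\pm i\pi/6}M(z_\pm^0),\qquad
J_\pm^0(\xi)=\ell_\pm e^{\mp i\pi/6}N(z_\pm^0).
\end{equation*}
Our comparison function is
\begin{equation*}
F(\xi)=\frac{\jmp{\rho}}{\jmp{\mu}}\,\xi\,(J_+^0+J_-^0)-(Q_+^0+Q_-^0).
\end{equation*}
It is holomorphic near each truncated sector
$K_R=\{|\xi|\leq R,\ |\arg\xi|\leq\pi/3\}$, the vertex included.

\begin{lem}\label{lem:limit}
For each $R>0$, uniformly on $K_R$,
\begin{equation*}
\lim_{s\to\infty}s^{-4/3}L(s^{2/3}\xi,s,0)=\frac{i\jmp{\mu}}{\mu_+\mu_-}F(\xi).
\end{equation*}
\end{lem}

\begin{proof}
Let $\zeta=s^{2/3}\xi$. In \eqref{eq:airy} we have $\delta_\pm=\ell_\pm s^{-1/3}$ and $z_\pm\to z_\pm^0$. We substitute $Y=s^{-1/3}Y'$ and use the decay of $\Ai$ in the directions $e^{\pm i\pi/6}$. This gives $s^{1/3}J_\pm\to J_\pm^0$ and $s^{-1/3}Q_\pm\to Q_\pm^0$ uniformly on $K_R$. Consequently
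\begin{gather*}
s^{1/3}L_{11}\to\sum_\pm\frac{J_\pm^0}{\mu_\pm},\qquad L_{12}\to2,\\
s^{-1/3}L_{21}\to\sum_\pm\Big(Q_\pm^0-\frac{\xi J_\pm^0}{\nu_\pm}\Big),\qquad s^{-1}L_{22}\to i\jmp{\nu^{-1}}.
\end{gather*}
By \eqref{dfn:L}, the limit in the lemma equals
\begin{equation*}
i\sum_\pm\Big\{\Big(\frac{\jmp{\nu^{-1}}}{\mu_\pm}-\frac{\jmp{\mu^{-1}}}{\nu_\pm}\Big)\xi J_\pm^0+\jmp{\mu^{-1}}Q_\pm^0\Big\}.
\end{equation*}
For both signs, the coefficient of $\xi J_\pm^0$ is $\jmp{\rho}/(\mu_+\mu_-)$. Since $\jmp{\mu^{-1}}=-\jmp{\mu}/(\mu_+\mu_-)$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:winding}
If $R$ is large, then $F$ has no zero on the boundary of $K_R$ and exactly one zero in its interior.
\end{lem}

\begin{proof}
Let $\xi=|\xi|e^{i\pi/3}$, where $\xi=0$ is allowed. Then $z_+^0\geq0$ and $z_-^0=xe^{2\pi i/3}$ with $x\geq0$. The numbers $e^{-i\pi/6}Q_+^0$ and $e^{-i\pi/6}\xi J_+^0$ are real, while
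\begin{equation*}
e^{-i\pi/6}Q_-^0=\ell_-^{-1}e^{-i\pi/3}M(xe^{2\pi i/3}),\qquad
e^{-i\pi/6}\xi J_-^0=|\xi|\ell_-e^{i\pi/3}N(xe^{2\pi i/3}).
\end{equation*}
Since $\jmp{\rho}/\jmp{\mu}>0$, Lemma \ref{lem:airy} shows that
\begin{equation}\label{eq:upper-ray}
\Im(e^{-i\pi/6}F(\xi))>0\quad\text{on the closed ray $\arg\xi=\pi/3$.}
\end{equation}
On the other ray the two fluids exchange their roles and all phases are conjugated. Hence
\begin{equation}\label{eq:lower-ray}
\Im(e^{i\pi/6}F(\xi))<0\quad\text{on the closed ray $\arg\xi=-\pi/3$.}
\end{equation}
By \eqref{eq:airy-asym}, $Q_\pm^0\sim(\xi/\nu_\pm)^{1/2}$ and $J_\pm^0\sim(\nu_\pm/\xi)^{1/2}$ as $|\xi|\to\infty$, uniformly in the sector. Thus $F(\xi)=c_2\xi^{1/2}(1+o(1))$, where by \eqref{eq:ratio}
\begin{equation*}
c_2=(\sqrt{\nu_+}+\sqrt{\nu_-})\Big(\frac{\jmp{\rho}}{\jmp{\mu}}-\frac{1}{\sqrt{\nu_+\nu_-}}\Big)>0.
\end{equation*}

We follow a continuous argument of $F$ counterclockwise along $\pd K_R$, starting at $\xi=0$. By \eqref{eq:upper-ray} and \eqref{eq:lower-ray}, the initial value $\vartheta_0$ can be taken in $(5\pi/6,7\pi/6)$. On the lower ray the argument stays in $(5\pi/6,11\pi/6)$, and so it reaches $11\pi/6+o(1)$ as $R\to\infty$. Along the arc it increases to $13\pi/6+o(1)$. On the upper ray it therefore stays in $(13\pi/6,19\pi/6)$, and it returns to $\xi=0$ with the value $\vartheta_0+2\pi$. The argument principle finishes the proof.
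\end{proof}

Lemmas \ref{lem:limit} and \ref{lem:winding} and Rouch\'e's theorem yield

\begin{prp}\label{prp:low}
Suppose $\jmp{\mu}\jmp{\nu}<0$. For all large $s$, the function $L(\cdot,s,0)$ has a simple zero $\zeta\neq0$ with $|\arg\zeta|<\pi/3$.
\end{prp}

\subsection{Analysis of high frequency part}
In this subsection we assume $c_*>0$. The leading term found below agrees with the expansion in \cite{HB83}.

\begin{lem}\label{lem:high}
As $s\to0$, uniformly for $\Re\zeta\geq0$ and $|\zeta|\leq2c_*s^2$,
\begin{alignat*}{2}
L_{11}&=\frac{\mu_++\mu_-}{2\mu_+\mu_-}+O(s),\qquad& L_{12}&=O(s),\\
L_{21}&=\frac{is}{2}\jmp{(\mu\nu)^{-1}}+O(s^2),\qquad& L_{22}&=2(\mu_++\mu_-)+O(s).
\end{alignat*}
\end{lem}

\begin{proof}
The function
\begin{equation*}
w_\pm^a=\Big\{1-\frac{i\alpha_\pm}{4\nu_\pm}(Y^2+Y)\Big\}e^{-Y}
\end{equation*}
satisfies $w_\pm^a(0)=1$ and $-(w_\pm^a)''+q_\pm w_\pm^a=O(s^2)$ in $L_2(0,\infty)$. By \eqref{eq:energy1d}, $w_\pm=w_\pm^a+O(s^2)$ in $L_2(0,\infty)$. The integral formulas for $J_\pm$ and $Q_\pm$ now give
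\begin{equation*}
J_\pm=\frac12-\frac{i\alpha_\pm}{8\nu_\pm}+O(s^2),\qquad Q_\pm=1+\frac{i\alpha_\pm}{4\nu_\pm}+O(s^2).
\end{equation*}
We insert these into the definitions of $L_{ij}$ and use $\sum_\pm\alpha_\pm/\nu_\pm=s\jmp{(\mu\nu)^{-1}}$.
\end{proof}

By \eqref{dfn:L} and \eqref{dfn:c}, it follows that
\begin{equation}\label{eq:Lhigh}
L(\zeta,s,S)=c_1(\zeta-c_*s^2)+O(s^3+|S|)
\end{equation}
in the same region. Rouch\'e's theorem on the circle $|\zeta-c_*s^2|=c_*s^2/2$ then gives

\begin{prp}\label{prp:high}
Suppose $c_*>0$. For all small $s$, the function $L(\cdot,s,0)$ has a simple zero with positive real part.
\end{prp}

The two regimes now combine as follows.

\begin{prp}\label{prp:zero}
Suppose $\mu_+\neq\mu_-$. Then there exist $s_*>0$ and a closed disc $\mathcal D\subset\{\Re\zeta>0\}$ such that $L(\cdot,s_*,0)$ has a zero in the interior of $\mathcal D$ and none on its boundary.
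\end{prp}

\begin{proof}
If $\jmp{\mu}\jmp{\nu}<0$, we use Proposition \ref{prp:low}. If $\jmp{\mu}\jmp{\nu}\geq0$, then the fluid with the larger $\mu$ also has the larger $\mu\nu$. So $c_*>0$, and we use Proposition \ref{prp:high}.
\end{proof}

\begin{rmk}
For two unbounded layers in Couette flow with $\sigma=\gamma_a=0$, Proposition $\ref{prp:zero}$ gives an unstable mode with wave number $(\tau/s_*)^{1/2}$. This proves the assertion of \cite{HB83} for all densities and all $\mu_+\neq\mu_-$.
\end{rmk}

\section{Growth rates for the linearized problem}

\subsection{A weak formulation}
Fix a real function $\chi\in C_0^\infty(-b,b)$ with $\chi(0)=1$, where $b=\min\{b_+,b_-\}$. For $h\in\BC$ and $\kappa\geq1$ with $|k|\leq C\kappa$, define
\begin{equation}\label{dfn:lift}
\eta(y)=\chi(\kappa y)h,\qquad \Bc=((V\eta)',-ikV\eta)^\SST.
\end{equation}
Then $\nabla_k\cdot\Bc=0$ in $\dot I$, $c_2(0)=0$, and $\jmp{\Bc}=\jmp{V'}h\Be_1$. On the support of $\eta$ we have $|V|\leq C\tau/\kappa$. Hence
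\begin{equation}\label{eq:liftest}
|\Bc|_{r,\kappa}\leq C_r\tau\kappa^{r-1/2}|h|\quad(r\geq0).
\end{equation}
Let
\begin{equation*}
\CV_k=\{\Bv\in H_0^1(-b_-,b_+)^2 : \nabla_k\cdot\Bv=0\},\qquad
a(\Bu,\Bw)=\tfrac12(\mu\BD_k(\Bu),\BD_k(\Bw)).
\end{equation*}
Integration by parts gives $a(\Bv,\Bv)\geq\min\{\mu_+,\mu_-\}\|\nabla_k\Bv\|^2$ for $\Bv\in\CV_k$.

In terms of $\Bv=\Bu+\Bc$, problem \eqref{eq:res} asks for $\Bv\in\CV_k$ and $h\in\BC$ such that $\lambda h=v_2(0)$ and
\begin{equation}\label{eq:weak}
(\rho(\lambda+ikV)\Bu+\rho V'u_2\Be_1,\Bw)+a(\Bu,\Bw)+S_kh\,\overline{w_2(0)}=(\Bf,\Bw)+\Bg\cdot\overline{\Bw(0)}
\end{equation}
for all $\Bw\in\CV_k$. Conversely, let $\Bv\in H^2(\dot I)^2$ solve this weak problem. If $k\neq0$, the first component of the momentum equation defines $\Fp$. If $k=0$, then $\Fp$ is defined by the second component, the normal stress condition, and $\Fp(-b_-)=0$. In both cases we recover \eqref{eq:res}.

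\subsection{Upper bounds}

\begin{prp}\label{prp:upper}
\begin{enumerate}[$(1)$]
\item For all $\tau>0$, we have $\Lambda(\tau)\leq C(1+\tau)$.
\item If $\sigma>0$, $S_{k_1}>0$, and $\tau$ is small, then every eigenvalue has negative real part.
\end{enumerate}
\end{prp}

\begin{proof}
Let $\lambda$ be an eigenvalue with wave number $k$ and $\Re\lambda\geq0$. Take $\kappa=|k|/k_1$ in \eqref{dfn:lift}. Since $v_2'=-ikv_1$, we have
\begin{equation}\label{eq:htrace}
|\lambda||h|=|v_2(0)|\leq|k|^{1/2}\|\Bv\|.
\end{equation}
We put $\Bw=\Bv$ in \eqref{eq:weak} and take the real part. By \eqref{eq:liftest} and the bound $|kV|\leq C\tau$ on the support of $\Bc$,
\begin{multline}\label{eq:energy}
\Re\lambda\,\big(\|\sqrt\rho\,\Bv\|^2+S_k|h|^2\big)+c\|\nabla_k\Bv\|^2\\
\leq C\tau\big\{\|\Bv\|^2+(|\lambda|+\tau)|k|^{-1/2}|h|\|\Bv\|+|k|^{1/2}|h|\|\nabla_k\Bv\|\big\}.
\end{multline}

(1) Let $\lambda\neq0$. By \eqref{eq:htrace} and $|k|\geq k_1$, we have $-S_k\Re\lambda\,|h|^2\leq C|\lambda|^{-1}\|\nabla_k\Bv\|^2$. Thus \eqref{eq:energy} gives
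\begin{equation*}
\Re\lambda\,\|\Bv\|^2+\|\nabla_k\Bv\|^2\leq C\tau\Big(1+\frac{\tau}{|\lambda|}\Big)\|\Bv\|^2+\frac{C(1+\tau)}{|\lambda|}\|\nabla_k\Bv\|^2.
\end{equation*}
If $\Re\lambda$ exceeds a large multiple of $1+\tau$, this forces $\Bv=0$. Then $h=0$ and $\Bu=0$, which is impossible.

(2) Now $S_k\geq ck^2$, and we may assume $\tau\leq1$. We claim that $|k|^{1/2}|h|\leq C\|\nabla_k\Bv\|$. For $|\lambda|\geq1$ this follows from \eqref{eq:htrace}. For $|\lambda|\leq1$ we test \eqref{eq:weak} with $\Bw=(i\kappa\chi'(\kappa y)/k,\chi(\kappa y))^\SST$. This gives
\begin{equation*}
k^2|h|\leq C|k|^{1/2}\|\nabla_k\Bv\|+C\tau|k||h|,
\end{equation*}
and the claim follows for small $\tau$. The right-hand side of \eqref{eq:energy} is therefore at most $C\tau\|\nabla_k\Bv\|^2$. For small $\tau$ we obtain $\Bv=0$ and $h=0$, again a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:large}}
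The upper bound is contained in Proposition \ref{prp:upper}. Let $s_*$ and $\mathcal D$ be as in Proposition \ref{prp:zero}. For large $\tau$, let $k$ be a point of $k_1\BZ$ nearest to $(\tau/s_*)^{1/2}$. As $\tau\to\infty$,
\begin{equation*}
k\to\infty,\qquad s=\frac{\tau}{k^2}\to s_*,\qquad S=\frac{\sigma}{k}-\frac{\jmp{\rho}\gamma_a}{k^3}\to0.
\end{equation*}
By Proposition \ref{prp:channel}, $L^k(\cdot,s,S)\to L(\cdot,s_*,0)$ uniformly on $\mathcal D$. Rouch\'e's theorem gives a zero $\zeta\in\mathcal D$ of $L^k(\cdot,s,S)$ for all large $\tau$. The eigenvalue $k^2\zeta$ has real part at least $c\tau$. \qed

\subsection{Proof of Theorem \ref{thm:all}}
Here the constants may depend on $\tau$, but they do not depend on $\sigma$. We have $s=\tau/k^2$ and $S=\sigma/k$. Moreover $\varepsilon_k=O(s/k)$ and $s=O(1/k)$ as $k\to\infty$. On the disc $|\zeta-c_*s^2|\leq c_*s^2/2$, Lemma \ref{lem:high} and Proposition \ref{prp:channel} give
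\begin{equation*}
L^k(\zeta,s,S)=c_1(\zeta-c_*s^2)+O\big(s^2/k+\sigma/k\big).
\end{equation*}
If $\sigma=0$, Rouch\'e's theorem yields a zero $\zeta=c_*s^2(1+O(k^{-1}))$ for all large $k$. This proves (1). For one such large $k$, a zero remains in the disc as long as $\sigma/k\leq cs^2$. This proves (2). \qed

\section{Nonlinear instability}

This section proves Theorem \ref{thm:nonlinear}. We fix $\tau$ with $\Lambda(\tau)>0$ and an integer $r\geq4$, and the constants may depend on both. Choose an eigenvalue $\lambda_0$, with wave number $k_0\neq0$, such that
\begin{equation*}
\gamma:=\Re\lambda_0>\Lambda(\tau)/2.
\end{equation*}
We look for the solution as a series in $e^{ik_0x_1+\lambda_0t}$ and its conjugate. This idea goes back to Lyapunov; see \cite{CFL03} for invariant manifolds and \cite{Gre00,GN19} for fluid instabilities. In our problem, the exponent $\lambda$ of each term is at least comparable to its wave number. Division by $\lambda$ in the kinematic condition therefore gains one derivative, and no smoothing by surface tension is needed.

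\subsection{Spaces of series}
For a pair $n=(n_1,n_2)$ of nonnegative integers with $|n|=n_1+n_2\geq1$, set
\begin{gather*}
k_{(n)}=(n_1-n_2)k_0,\qquad \lambda_{(n)}=n_1\lambda_0+n_2\overline{\lambda_0},\\
\kappa_n=\big(|n|+(n_1-n_2)^2\big)^{1/2},\qquad e_n=e^{ik_{(n)}y_1+\lambda_{(n)}t}.
\end{gather*}
Then $e_ne_{n'}=e_{n+n'}$ and $\kappa_{n+n'}\leq\kappa_n+\kappa_{n'}$. Since $\Re\lambda_{(n)}=|n|\gamma$, we also have
\begin{equation}\label{eq:cone}
|\lambda_{(n)}|+k_{(n)}^2\leq C\kappa_n^2\leq C'\big(\Re\lambda_{(n)}+k_{(n)}^2\big),\qquad
\kappa_n\leq C|\lambda_{(n)}|.
\end{equation}
For $j\geq1$, let $\CE^j$ be the space of series $u=\sum_nu_n(y_2)e_n$ with
\begin{equation*}
\|u\|_{\CE^j}=\sum_n|u_n|_{j,\kappa_n}<\infty.
\end{equation*}

The space $\CE^j$ is a Banach algebra. To see this, consider a product $u_nv_{n'}$ with $\kappa_n\geq\kappa_{n'}$, so that $\kappa_{n+n'}\leq2\kappa_n$. In the Leibniz formula, we estimate the factor coming from $v_{n'}$ in $L_\infty$ by \eqref{eq:sob}. The only exception is the term where all $j$ derivatives fall on $v_{n'}$, and there we estimate $u_n$ in $L_\infty$. This gives
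\begin{equation*}
|u_nv_{n'}|_{j,\kappa_{n+n'}}\leq C|u_n|_{j,\kappa_n}|v_{n'}|_{j,\kappa_{n'}}.
\end{equation*}

By \eqref{eq:cone}, $\nabla$ maps $\CE^{j+1}$ into $\CE^j$ and $\pd_t$ maps $\CE^{j+2}$ into $\CE^j$. Piecewise polynomials in $y_2$ act as bounded multipliers. By \eqref{eq:sob}, the traces of $u\in\CE^j$ satisfy
\begin{equation*}
\sum_n\kappa_n^{j-1/2}|u_n(0\pm)|\leq C\|u\|_{\CE^j}.
\end{equation*}
For $t\leq0$, such a series converges to a function of class $C^{j-1}$ in each closed layer. Its $H^j$ norm at time $t$ is at most $Ce^{\gamma t}\|u\|_{\CE^j}$.

\subsection{Resolvent estimates}

\begin{lem}\label{lem:resolvent}
Let $|n|\geq2$ and $(k,\lambda,\kappa)=(k_{(n)},\lambda_{(n)},\kappa_n)$. For every $\Bf\in H^{r-2}(\dot I)^2$ and $\Bg\in\BC^2$, problem \eqref{eq:res} has a solution, and $(\Bu,h)$ is unique. The field $\Bv=\Bu+\Bc\in\CV_k$ and the pressure satisfy
\begin{equation*}
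|\Bv|_{r,\kappa}+|(\Fp,\nabla_k\Fp)|_{r-2,\kappa}\leq CZ,\qquad Z:=|\Bf|_{r-2,\kappa}+\kappa^{r-3/2}|\Bg|,
\end{equation*}
with a constant $C$ independent of $n$.
\end{lem}

\begin{proof}
{\bf Step 1.} We first solve
\begin{equation}\label{eq:principal}
\lambda(\rho\Bv,\Bw)+a(\Bv,\Bw)+\frac{\sigma k^2}{\lambda}v_2(0)\overline{w_2(0)}=(\Bf,\Bw)+\Bg\cdot\overline{\Bw(0)}\quad(\Bw\in\CV_k).
\end{equation}
By \eqref{eq:cone} and $\Re\lambda^{-1}>0$, the real part of the left-hand side at $\Bw=\Bv$ is at least $c|\Bv|_{1,\kappa}^2$. The Lax-Milgram theorem and \eqref{eq:sob} give a unique solution, and $\kappa^{r-1}|\Bv|_{1,\kappa}\leq CZ$.

In $\dot I$, the vorticity $\omega=v_1'-ikv_2$ satisfies
\begin{equation*}
\mu\omega''=(\mu k^2+\rho\lambda)\omega-(f_1'-ikf_2).
\end{equation*}
We know that $\kappa^{r-1}\|\omega\|\leq CZ$. The equation then gives $\kappa^{r-3}\|\omega''\|\leq CZ$, and \eqref{eq:sob} gives $\kappa^{r-2}\|\omega'\|\leq CZ$. Repeated differentiation of the equation yields $|\omega|_{r-1,\kappa}\leq CZ$. Finally, $v_1'=\omega+ikv_2$ and $v_2'=-ikv_1$ show that $|\Bv|_{r,\kappa}\leq CZ$.

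{\bf Step 2.} Let $h=v_2(0)/\lambda$. Problem \eqref{eq:weak} is \eqref{eq:principal} with the additional data
\begin{align*}
\Bf^*&=-\rho(ikV\Bv+V'v_2\Be_1)+\rho(\lambda+ikV)\Bc+\rho V'c_2\Be_1-\mu\Delta_k\Bc,\\
\Bg^*&=-\jmp{\mu\BD_k(\Bc)\Be_2}+\jmp{\rho}\gamma_ah\Be_2.
\end{align*}
By \eqref{eq:sob} and \eqref{eq:cone},
\begin{equation}\label{eq:gain}
\kappa^{r+1/2}|h|\leq C\frac{\kappa}{|\lambda|}|\Bv|_{r,\kappa}\leq C|\Bv|_{r,\kappa}.
\end{equation}
Together with \eqref{eq:liftest}, this gives
\begin{equation*}
|\Bf^*|_{r-2,\kappa}+\kappa^{r-3/2}|\Bg^*|\leq C\kappa^{-1}|\Bv|_{r,\kappa}.
\end{equation*}
A Neumann series therefore solves \eqref{eq:weak}, with a uniform bound, for all but finitely many $n$.

For each of the remaining $n$, the map $\Bv\mapsto(\Bf^*,\Bg^*)$ is compact from $H^r(\dot I)^2$ into $H^{r-2}(\dot I)^2\times\BC^2$. By the Fredholm alternative, it suffices to prove uniqueness. If $k\neq0$, then $\lambda$ is not an eigenvalue, because $\Re\lambda\geq2\gamma>\Lambda(\tau)$. If $k=0$, then $v_2=0$, $h=0$, and $\Bc=0$. The homogeneous problem reduces to $\lambda(\rho\Bv,\Bw)+a(\Bv,\Bw)=0$, and so $\Bv=0$.

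The estimate of $\Fp$ follows from its construction after \eqref{eq:weak}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nonlinear}}

{\bf Step 1: Transformation to fixed layers.}
Let $X$ be the real Banach space of all $\Bv\in(\CE^r)^2$ such that $\Bv_n\in\CV_{k_{(n)}}$ and $\Bv_{(n_2,n_1)}=\overline{\Bv_{(n_1,n_2)}}$. For $\Bv\in X$, define
\begin{equation*}
h_n=\frac{\Bv_n(0)\cdot\Be_2}{\lambda_{(n)}},\qquad H=\sum_nh_ne_n,\qquad \eta=\sum_n\chi(\kappa_ny_2)h_ne_n.
\end{equation*}
By \eqref{eq:gain}, which holds also for $|n|=1$, we have $\|\eta\|_{\CE^{r+1}}\leq C\|\Bv\|_{\CE^r}$. If $\Bv$ is small, then for each $t\leq0$ the map
\begin{equation*}
\Theta(y,t)=(y_1,y_2+\eta(y,t))
\end{equation*}
is a diffeomorphism of $\Omega$. It is the identity near the walls and maps the two flat layers onto $\Omega_\pm(t)$.

Following Beale \cite{Bea84}, we define the velocity by
\begin{equation*}
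\BU\circ\Theta=\BA(V\Be_1+\Bv),\qquad
\BA=\frac{\nabla\Theta}{1+\pd_2\eta}=\frac{1}{1+\pd_2\eta}\begin{pmatrix}1&0\\ \pd_1\eta&1+\pd_2\eta\end{pmatrix}.
\end{equation*}
Then $\dv\BU=0$, $\jmp{\BU}=0$, and $\BU$ has the prescribed values on the walls. On the interface $\BA^\SST\Bn=\Be_2$, and thus $\BU\cdot\Bn=v_2=\pd_tH$. Only the momentum equation and the stress condition in \eqref{eq:NS} remain to be solved.

In each layer, set
\begin{equation*}
\wtd\Bu=(\BU-V_\pm(x_2)\Be_1)\circ\Theta=\BA(V\Be_1+\Bv)-V_\pm(y_2+\eta)\Be_1.
\end{equation*}
Let $\pd_j^\Theta=\pd_j-(1+\pd_2\eta)^{-1}(\pd_j\eta)\pd_2$ for $j\in\{t,1,2\}$, and define $\nabla^\Theta$, $\Delta^\Theta$, $\BD^\Theta$ accordingly. The fields $V_\pm(x_2)\Be_1$ solve the momentum equation for all $x_2$. Their viscous stresses coincide, since $\mu_+V_+'=\mu_-V_-'$. Therefore, with $\Fp=P\circ\Theta$, the two remaining equations are equivalent to
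\begin{equation}\label{eq:flat}
\BF(\Bv)+\nabla\Fp=0\ \text{ for $y_2\neq0$},\qquad \BG(\Bv)+\jmp{\Fp}\Be_2=0\ \text{ for $y_2=0$},
\end{equation}
where
\begin{align*}
\BF(\Bv)&=(\nabla\Theta)^\SST\Big\{\rho\big(\pd_t^\Theta+V_\pm(y_2+\eta)\pd_1^\Theta+\wtd\Bu\cdot\nabla^\Theta\big)\wtd\Bu\\
&\hspace{8em}+\rho V_\pm'(y_2+\eta)\wtd u_2\Be_1-\mu\Delta^\Theta\wtd\Bu\Big\},\\
\BG(\Bv)&=-\BA^\SST\jmp{\mu\BD^\Theta(\wtd\Bu)}\Bn-(\sigma\CK(H)+\jmp{\rho}\gamma_aH)\Be_2.
\end{align*}

{\bf Step 2: The nonlinear terms.}
We have $\nabla\eta\in\CE^r$ and $\pd_t\eta\in\CE^{r-1}$. The spaces $\CE^j$ are Banach algebras, so the power series of $(1+\pd_2\eta)^{-1}$ and $(1+(\pd_1\eta)^2)^{-1/2}$ converge for small $\Bv$. It follows that
\begin{equation*}
\Bv\mapsto\wtd\Bu\in(\CE^r)^2\quad\text{and}\quad \Bv\mapsto\BF(\Bv)\in(\CE^{r-2})^2
\end{equation*}
are analytic near $0\in X$. Likewise, $\BG(\Bv)$ is a sum of traces of analytic maps into $(\CE^{r-1})^2$. Hence $(\BF,\BG)$ is analytic near $0$ with respect to the norm
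\begin{equation*}
\|(\BF,\BG)\|_*=\sum_n\big(|\BF_n|_{r-2,\kappa_n}+\kappa_n^{r-3/2}|\BG_n|\big).
\end{equation*}

The constant term of $\wtd\Bu$ is zero, and its linear part is
\begin{equation*}
\Bv-(\pd_2(V\eta),-\pd_1(V\eta))^\SST.
\end{equation*}
The $n$th coefficient of this field is $\Bv_n-\Bc$, with $\Bc$ as in \eqref{dfn:lift}; it is the good unknown of Alinhac \cite{Ali89}. Every term of $\BF$ and $\BG$ contains a factor $\wtd\Bu$ or $H$, possibly differentiated. Thus the linear part of \eqref{eq:flat} is, coefficient by coefficient, the left-hand side of the momentum equation and of the stress condition in \eqref{eq:res}.

Let $\CR(\Bv)$ be $(\BF(\Bv),\BG(\Bv))$ minus its linear part. The coefficients of $\CR(\Bv)$ with $|n|=1$ vanish, and for small $\Bv,\Bv'$
\begin{equation}\label{eq:quad}
\|\CR(\Bv)-\CR(\Bv')\|_*\leq C(\|\Bv\|_{\CE^r}+\|\Bv'\|_{\CE^r})\|\Bv-\Bv'\|_{\CE^r}.
\end{equation}

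{\bf Step 3: The fixed point.}
Let $(\Bu^0,h^0)$ be an eigenfunction for $(k_0,\lambda_0)$. It is smooth in each closed layer, since it solves ordinary differential equations with smooth coefficients. Let $\Bv^0\in X$ have the coefficient $\Bu^0+\Bc$ at $n=(1,0)$, its conjugate at $n=(0,1)$, and no other coefficients.

Let $\CS$ be the operator which applies the solution map $(\Bf,\Bg)\mapsto\Bv$ of Lemma \ref{lem:resolvent} to each coefficient with $|n|\geq2$. It is bounded from $\|\cdot\|_*$ to $\|\cdot\|_{\CE^r}$. By uniqueness, it preserves the conjugation symmetry. In view of \eqref{eq:quad}, for small $\varepsilon>0$ the map
\begin{equation*}
\Bv\mapsto\varepsilon\Bv^0-\CS\CR(\Bv)
\end{equation*}
is a contraction of the ball of radius $2\varepsilon\|\Bv^0\|_{\CE^r}$ in $X$. Its fixed point satisfies $\|\Bv-\varepsilon\Bv^0\|_{\CE^r}\leq C\varepsilon^2$.

The pressures of the eigenfunction and of Lemma \ref{lem:resolvent} sum to a real series $\Fp$ with $\Fp,\nabla\Fp\in\CE^{r-2}$. The pair $(\Bv,\Fp)$ solves \eqref{eq:flat}. Since $r\geq4$, we obtain a classical solution of \eqref{eq:NS} for $t\leq0$.

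{\bf Step 4: The estimates.}
The derivatives of $\Theta$ of orders $1,\dots,r$ are bounded. So the upper bound in Theorem \ref{thm:nonlinear} follows from $\wtd\Bu\in(\CE^r)^2$ and $\eta\in\CE^{r+1}$.

The coefficients of $\wtd\Bu$ with $|n|=1$ are $\varepsilon\Bu^0$ and its conjugate. The remaining part of $\wtd\Bu$ has norm $O(\varepsilon^2)$. Hence, uniformly for $t\leq0$,
\begin{equation*}
U_2\circ\Theta=\wtd u_2=2\varepsilon\Re\big(u_2^0(y_2)e^{ik_0y_1+\lambda_0t}\big)+O(\varepsilon^2e^{2\gamma t})\quad\text{in $L_2(\Omega)$.}
\end{equation*}
The function $u_2^0$ is not identically zero. Otherwise $\nabla_{k_0}\cdot\Bu^0=0$ and $\lambda_0h^0=u_2^0(0)$ would give $(\Bu^0,h^0)=0$. As $k_0\neq0$, the first term on the right has $L_2$ norm equal to $c\varepsilon e^{\gamma t}$ with a constant $c>0$. Fixing a small $\varepsilon$, we obtain the lower bound, and Theorem \ref{thm:nonlinear} is proved. \qed

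\appendix
\section{Two inequalities for Airy functions}

We use the following classical facts; see \cite[Chapter 9]{NIST} and \cite[Appendix]{DR81}. On $[0,\infty)$, the function $\Ai$ is positive and decreasing, and $\Bi$ is positive and increasing. Moreover
\begin{gather*}
\Ai\Bi'-\Ai'\Bi=\frac1\pi,\qquad \int_0^\infty\Ai(x)\,dx=\frac13,\\
\Ai(xe^{2\pi i/3})=\frac12e^{i\pi/3}(\Ai(x)-i\Bi(x)).
\end{gather*}
The functions \eqref{dfn:MN} satisfy
\begin{equation}\label{eq:airy-asym}
M(z)=z^{1/2}(1+o(1)),\qquad N(z)=z^{-1/2}(1+o(1))
\end{equation}
as $|z|\to\infty$, uniformly for $|\arg z|\leq2\pi/3$.

\begin{lem}\label{lem:airy}
For every $x\geq0$,
\begin{equation*}
\Im\big(e^{-i\pi/3}M(xe^{2\pi i/3})\big)<0,\qquad \Im\big(e^{i\pi/3}N(xe^{2\pi i/3})\big)>0.
\end{equation*}
\end{lem}

\begin{proof}
Set $\Phi=\Ai-i\Bi$. Differentiating and integrating the formula for $\Ai(xe^{2\pi i/3})$, we find
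\begin{equation*}
e^{-i\pi/3}M(xe^{2\pi i/3})=\frac{\Phi'(x)}{\Phi(x)},\qquad
e^{i\pi/3}N(xe^{2\pi i/3})=\frac{1}{\Phi(x)}\Big(\frac23+\int_0^x\Phi(x')\,dx'\Big).
\end{equation*}
The imaginary part of the first expression is $-1/(\pi|\Phi(x)|^2)$. That of the second is
\begin{equation*}
\frac{1}{|\Phi(x)|^2}\Big\{\frac23\Bi(x)+\int_0^x\big(\Ai(x')\Bi(x)-\Ai(x)\Bi(x')\big)\,dx'\Big\}.
\end{equation*}
It is positive, because the integrand is nonnegative by the monotonicity of $\Ai$ and $\Bi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ali89} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, Comm. Partial Differential Equations 14 (1989), 173--230.

\bibitem{Bea84} J. T. Beale, Large-time regularity of viscous surface waves, Arch. Rational Mech. Anal. 84 (1984), 307--352.

\bibitem{CFL03} X. Cabr\'e, E. Fontich, and R. de la Llave, The parameterization method for invariant manifolds I, Indiana Univ. Math. J. 52 (2003), 283--328.

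\bibitem{CH00} F. Charru and E. J. Hinch, `Phase diagram' of interfacial instabilities in a two-layer Couette flow and mechanism of the long-wave instability, J. Fluid Mech. 414 (2000), 195--223.

\bibitem{CLWZ20} Q. Chen, T. Li, D. Wei, and Z. Zhang, Transition threshold for the 2-D Couette flow in a finite channel, Arch. Ration. Mech. Anal. 238 (2020), 125--183.

\bibitem{DR81} P. G. Drazin and W. H. Reid, Hydrodynamic Stability, Cambridge University Press, 1981.

\bibitem{Gre00} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, Comm. Pure Appl. Math. 53 (2000), 1067--1091.

\bibitem{GN19} E. Grenier and T. T. Nguyen, $L^\infty$ instability of Prandtl layers, Ann. PDE 5 (2019).

\bibitem{HB83} A. P. Hooper and W. G. C. Boyd, Shear-flow instability at the interface between two viscous fluids, J. Fluid Mech. 128 (1983), 507--528.

\bibitem{HB87} A. P. Hooper and W. G. C. Boyd, Shear-flow instability due to a wall and a viscosity discontinuity at the interface, J. Fluid Mech. 179 (1987), 201--225.

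\bibitem{JR93} D. D. Joseph and Y. Y. Renardy, Fundamentals of Two-Fluid Dynamics, Part I, Springer, 1993.

\bibitem{Kr26} M. Krstic, Stabilization of Yih's viscosity jump interface in a channel, arXiv:2609.22384.

\bibitem{NIST} F. W. J. Olver, D. W. Lozier, R. F. Boisvert, and C. W. Clark (eds.), NIST Handbook of Mathematical Functions, Cambridge University Press, 2010.

\bibitem{PS10} J. Pr\"uss and G. Simonett, On the Rayleigh-Taylor instability for the two-phase Navier-Stokes equations, Indiana Univ. Math. J. 59 (2010), 1853--1871.

\bibitem{RJ86} M. Renardy and D. D. Joseph, Hopf bifurcation in two-component flow, SIAM J. Math. Anal. 17 (1986), 894--910.

\bibitem{Ren85} Y. Renardy, Instability at the interface between two shearing fluids in a channel, Phys. Fluids 28 (1985), 3441--3443.

\bibitem{Rom73} V. A. Romanov, Stability of plane-parallel Couette flow, Funct. Anal. Appl. 7 (1973), 137--146.

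\bibitem{Sai21} H. Saito, Time-decay estimates for linearized two-phase Navier-Stokes equations with surface tension and gravity, arXiv preprint, March 2021.

\bibitem{SS11} Y. Shibata and S. Shimizu, Maximal $L_p$-$L_q$ regularity for the two-phase Stokes equations; model problems, J. Differential Equations 251 (2011), 373--419.

\bibitem{WT12} Y. Wang and I. Tice, The viscous surface-internal wave problem: nonlinear Rayleigh-Taylor instability, Comm. Partial Differential Equations 37 (2012), 1967--2028.

\bibitem{YH88} S. G. Yiantsios and B. G. Higgins, Linear stability of plane Poiseuille flow of two superposed fluids, Phys. Fluids 31 (1988), 3225--3238.

\bibitem{Yih67} C.-S. Yih, Instability due to viscosity stratification, J. Fluid Mech. 27 (1967), 337--352.

\end{thebibliography}

\end{document}
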